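\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[bookmarks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Nb}{\mathbf N}
\newcommand{\Mb}{\mathbf M}
\newcommand{\ee}{\mathbf e}
\newcommand{\sw}{\mathsf s}
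\newcommand{\sg}{(-1)^{\#\alpha}}
\newcommand{\htau}{\widehat\tau}
\newcommand{\bcov}{{\scriptscriptstyle\mathrm{BCOV}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{On the worldsheet form of genus one mirror symmetry for~Gepner~models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bershadsky--Cecotti--Ooguri--Vafa (BCOV) defined their genus one amplitude as a modular integral attached to a superconformal field theory. For a Calabi--Yau target, their work predicts that it is computed by the analytic torsions of the target and of its mirror. We prove this, as an exact identity of real numbers, for the Gepner model of the Fermat Calabi--Yau hypersurface in every dimension. We also prove it for all Greene--Plesser mirror pairs of threefolds, where the orders of the first homology groups enter, and for all Greene--Plesser pairs of any dimension up to a rational factor. The proof combines derivatives of weight one Eisenstein series with the arithmetic Riemann--Roch theorem on singular integral models. It also yields Chowla--Selberg formulas for the BCOV invariant that include the algebraic factor.
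\end{abstract}

\subjclass[2020]{Primary: 14J33, 58J52, 81T40. Secondary: 14G40, 11F11.}
\keywords{Genus one mirror symmetry, BCOV invariant, Gepner models, Eisenstein series, arithmetic Riemann--Roch theorem}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article deals with genus one mirror symmetry in the form in which Bershadsky, Cecotti, Ooguri and Vafa first proposed it \cite{BCOV93,BCOV94}. Their basic object is an amplitude $F_1$ attached to a superconformal field theory. Both the genus one Gromov--Witten invariants and the analytic torsion were extracted from it by physical arguments. The resulting relation between these two quantities was proved by Fang--Lu--Yoshikawa \cite{FLY} for the quintic, and by Eriksson--Freixas i Montplet--Mourougane \cite{EFM22} for hypersurfaces of every dimension, in both cases using work of Zinger \cite{Zinger}. The amplitude itself does not appear in those theorems. We compute it for the Gepner models and identify it with analytic torsion.

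\subsection{The worldsheet form of the BCOV conjecture}
Consider a unitary $N=(2,2)$ superconformal field theory of central charge $3d$. Its Ramond--Ramond sector carries Hamiltonians $H_L,H_R\geq0$ and fermion numbers $F_L,F_R$. For $\tau=\tau_1+i\tau_2$ in the upper half-plane and $q=e^{2\pi i\tau}$, put
\[
 \Theta(\tau)=\Tr\left((-1)^FF_LF_R\,q^{H_L}\bar q^{H_R}\right).
\]
The amplitude of \cite{CV,BCOV93} is $F_1=\int_{\mathcal F}\Theta\,d\tau_1d\tau_2/\tau_2$, where $\mathcal F$ is the standard fundamental domain of $\mathrm{SL}_2(\ZZ)$. It diverges in general, because $\Theta$ tends to a constant $\Theta_\infty$ at the cusp. We define the \emph{worldsheet torsion} $\TT$, a regularized value of $e^{-F_1}$, by
\begin{equation}\label{eq:defT}
 \int_{\mathcal F\cap\{\tau_2\leq Y\}}\Theta\,\frac{d\tau_1d\tau_2}{\tau_2}
 =\Theta_\infty\log(4\pi e^{\gamma_0}Y)-\log\TT+o(1),\qquad Y\to\infty,
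\end{equation}
where $\gamma_0$ is Euler's constant. Through the Rankin--Selberg method \cite{Zagier}, this is the zeta regularization of the spectrum with $H_L=H_R>0$. We shall only use \eqref{eq:defT}.

On the geometric side, a Calabi--Yau manifold $X$ has a BCOV invariant $\tau_\bcov(X)$, built from the determinants of its Dolbeault Laplacians \cite{FLY,EFM21}. We follow the normalization of \cite[\S2.2]{EFM22}. That normalization involves the lattices $H^k(X,\ZZ)$, and we rescale them by $(2\pi)^{k/2}$. This amounts to working with
\[
 \htau(X)=(2\pi)^{\frac12\sum_k(-1)^kk^2\dim H^k(X)}\,\tau_\bcov(X).
\]

For the sigma model on a Calabi--Yau $d$-fold $X$, BCOV argue that $F_1$ is the sum of a function of the complex structure and a function of the K\"ahler class. The first is the analytic torsion of $X$, and mirror symmetry turns the second into the analytic torsion of the mirror $X^\vee$. The prediction is therefore
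\begin{equation}\label{eq:prediction}
 \TT=c\cdot\htau(X)\,\htau(X^\vee)^{(-1)^{d+1}},
\end{equation}
with a constant $c$ that they leave undetermined. For $d=1$ one has $\htau(\CC/(\ZZ+U\ZZ))=4\pi\operatorname{Im}(U)|\eta(U)|^4$, and the integral of Dixon--Kaplunovsky--Louis \cite{DKL} is exactly \eqref{eq:prediction} with $c=1$. To our knowledge, \eqref{eq:prediction} has only been verified for tori and along the untwisted moduli of their orbifolds.

\subsection{Gepner models and Greene--Plesser pairs}\label{subsec:GP}
The sigma model on a general Calabi--Yau manifold has not been constructed. At Fermat points, an exactly solvable theory was proposed by Gepner \cite{Gepner}, and mirror manifolds were first found by orbifolding it \cite{GP}.

Fix $d\geq3$, put $r=d+2$, and let $N_1,\ldots,N_r$ be positive integers with $\sum1/N_i=1$. Write $C_N=\frac1N\ZZ/\ZZ$. The group $\prod C_{N_i}$ carries the perfect pairing $\langle\alpha,\beta\rangle=\sum N_i\alpha_i\beta_i\in\QQ/\ZZ$, and contains $J=(1/N_1,\ldots,1/N_r)$. Let $G$ be a subgroup with $J\in G\subset J^\perp$. Then $G^\vee=G^\perp$ has the same property.

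The \emph{Gepner model} of these data is the orbifold by $G$ of the tensor product of the diagonal $N=2$ minimal models of levels $N_i-2$. Its partition function is recalled in \S\ref{subsec:partition}. The groups $G$ and $G^\vee$ act diagonally on the weighted projective hypersurface $\sum x_i^{N_i}=0$. A \emph{Greene--Plesser pair} $(X,X^\vee)$ consists of projective crepant toric resolutions of the quotients by $G$ and by $G^\vee$. Such resolutions always exist when $d=3$.

In every dimension there is the \emph{Fermat pair}, with $N_i=d+2$ and $G=\langle J\rangle$. Here $X$ is the Fermat hypersurface in $\PP^{d+1}$, and we take for $X^\vee$ the resolution induced by a crepant toric resolution of $\PP^{d+1}/G^\vee$. It is the fiber $Z_0$ of the mirror family of \cite{EFM22}.

\subsection{Main results}
At an isolated point of moduli, \eqref{eq:prediction} has content only if $c$ is controlled. We show that the normalizations that give $c=1$ for elliptic curves continue to do so, up to a correction coming from integral homology.

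\begin{maintheorem}
Let $(X,X^\vee)$ be a Greene--Plesser pair of dimension $d\geq3$, and let $\TT$ be the worldsheet torsion of its Gepner model.
\begin{enumerate}
\item For the Fermat pair of any dimension,
\[
 \TT=\htau(X)\,\htau(X^\vee)^{(-1)^{d+1}}.
\]
\item For every pair of dimension $3$,
\[
 \TT=|H_1(X,\ZZ)|^2\,|H_1(X^\vee,\ZZ)|^2\;\htau(X)\,\htau(X^\vee).
\]
\item For every pair, \eqref{eq:prediction} holds with $c\in\QQ_{>0}$.
\end{enumerate}
\end{maintheorem}

In the first case, the main theorem of \cite{EFM22} shows that $\htau(X^\vee)$ is a value of the real analytic function whose holomorphic limit is the genus one Gromov--Witten potential of $X$. The field theory, the analytic torsion and the count of elliptic curves are thus related as BCOV predicted.

The theorem concerns the Gepner points only, and says nothing about deformations of the field theory. In the third case we obtain a determinantal expression for $c$, but we do not evaluate it.

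Some neighbouring results should be mentioned. Tang--Yan \cite{TY} compare $\tau_\bcov$ of a hypersurface, up to a constant, with the torsion of a Witten Laplacian on $\CC^{d+2}$. That is a problem in finitely many variables, and the mirror does not enter. Threshold corrections in Gepner models have been studied in the physics literature, see for instance \cite{ABSS,DKK}.

\subsection{Overview of the proof}
We evaluate the two sides separately.

\subsubsection*{The modular integral}
The function $\Theta$ is a sesquilinear expression in Eisenstein series of weight one. The derivatives of these series in the spectral parameter provide a primitive of the integrand, so Stokes' theorem reduces $\TT$ to a finite sum over the Ramond ground states (Theorem \ref{thm:cft}). This use of derivatives and of Stokes' theorem is borrowed from Kudla--Rapoport--Yang \cite{KRY} and Bruinier--Funke \cite{BF}.

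\subsubsection*{Arithmetic Riemann--Roch}
The idea of computing the BCOV invariant with the theorem of Gillet--Soul\'e is that of \cite{EFM22}, where the base ring is $\QQ$. To obtain exact values we work over $\ZZ$, on a model that may be very singular at the primes dividing the $N_i$. The contribution of these primes is computed stratum by stratum, and reduces to indices of character lattices. The outcome is Theorem \ref{thm:geom}. It contains one further term, the \emph{defect}, which compares Hodge lattices with integral cohomology and is studied in Section \ref{sec:defect}.

\subsubsection*{Comparison}
The $\Gamma$ values on the two sides match directly. Many of the algebraic terms of $\htau(X)$ have no counterpart in $\TT$, and cancel against those of $\htau(X^\vee)$. The others agree because $\mathrm{SL}_2(\ZZ)$ has no modular form of weight two.

\subsection{Application to Chowla--Selberg formulas}
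When $d+2$ is prime, \cite[Thm.~7.2]{EFM22} expresses $\tau_\bcov(Z_0)$ through $\Gamma$ values up to an algebraic number. Theorem \ref{thm:geom} and Section \ref{sec:defect} give the exact value, for both members of the Fermat pair in every dimension and for all the threefolds above. Put $\gamma(x)=\Gamma(x)/\Gamma(1-x)$. For the Fermat quintic and its mirror we find
\begin{equation}\label{eq:quintic}
\begin{gathered}
 \htau(X)=5^{-39}\gamma(\tfrac15)^{245/3}\gamma(\tfrac25)^{55},\qquad
 \htau(X^\vee)=5^{-21}\gamma(\tfrac15)^{295/3}\gamma(\tfrac25)^{5},\\
 \TT=5^{-60}\gamma(\tfrac15)^{180}\gamma(\tfrac25)^{60}.
\end{gathered}
\end{equation}

\section{The worldsheet torsion of a Gepner model}\label{sec:cft}
In this section we evaluate the integral \eqref{eq:defT}. We also derive two identities for the charges of the ground states, which will be needed in the final comparison.

\subsection{Notation}
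We write $\ee(x)=e^{2\pi ix}$ and $[r]=\{1,\ldots,r\}$. Elements of $C_N$ are represented in $[0,1)$, and $\delta$ is the indicator function of $0$. Two odd functions on $C_N$ are defined by
\[
 \sw(x)=\tfrac12-x,\qquad \ell(x)=\sw(x)\log N-\log\gamma(x)\qquad(x\neq0),
\]
and $\sw(0)=\ell(0)=0$. For $\alpha\in\prod C_{N_i}$, let $\#\alpha$ be the cardinality of its support, and put
\[
 |\alpha|=\sum\alpha_i,\qquad \sw(\alpha)=\sum\sw(\alpha_i),\qquad
 \ell(\alpha)=\sum\ell(\alpha_i),\qquad \Gamma_\alpha=\prod_{\alpha_i\neq0}\gamma(\alpha_i).
\]
Let $\Pc$ be the set of pairs $(\alpha,\beta)\in G^\vee\times G$ with disjoint supports. For $F\subset[r]$, let $\Pc_F$ consist of the pairs for which $F$ is the complement of the union of the supports. Each $\Pc_F$ is stable under $\alpha\mapsto-\alpha$ and under $\beta\mapsto-\beta$. The set $\Pc_\emptyset$ indexes the Ramond ground states. We put
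\[
 Q=Q(\alpha,\beta)=\sw(\alpha)-\sw(\beta),\qquad \chi=\sum_{\Pc_\emptyset}\sg .
\]

For a function $h$ on $C_N^2$ and $u=(u_1,u_2)\in C_N^2$, let $\widehat h(u)=\sum_j\ee(Nju_2)h(j,u_1)$. Orthogonality of characters gives
\begin{equation}\label{eq:orth}
 \frac1{|G|}\sum_{\beta,\beta'\in G}\prod_i\widehat h_i(\beta_i,\beta'_i)
 =\sum_{(\alpha,\beta)\in G^\vee\times G}\prod_ih_i(\alpha_i,\beta_i).
\end{equation}
Finally, put $\epsilon(j,k)=\delta(k)-\delta(j)$, and $g_\phi(j,k)=\delta(k)\phi(j)+\delta(j)\phi(k)$ for $\phi$ real and odd.

\subsection{The partition function}\label{subsec:partition}
The Ramond supercharacters of the minimal model of level $N-2$ are indexed by $j,k\in C_N$:
\[
 I_{j,k}(\tau,w)=(w^{\frac12}-w^{-\frac12})\prod_{n\geq1}\frac{(1-wq^n)(1-w^{-1}q^n)}{(1-q^n)^2}
 \Bigl(\sum_{m,n\geq0}-\sum_{m,n<0}\Bigr)q^{Nmn}w^{n-m}.
\]
The sums run over $m\in j+\ZZ$ and $n\in k+\ZZ$, and the geometric series with $mn=0$ are summed as rational functions of $w^{1/N}$. This is the product formula of \cite{Matsuo}, expanded by Kronecker's identity. The usual labels are $l+1=N(j+k)$ and $m=N(j-k)$, and we have reversed the sign of the charge. One has $I_{-k,-j}=-I_{j,k}$. The twisted partition functions are
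\[
 Z_u=\frac12\sum_{j,k\in C_N}\ee\bigl(Nu_2(j-k+u_1)\bigr)\,I_{j,k}\,\overline{I_{j+u_1,k-u_1}},\qquad u\in C_N^2,
\]
and the partition function of the orbifold is the average of their products over $G^2$; see \cite{Gepner,GP} and \cite[\S4.2]{KYY}. Thus
\begin{equation}\label{eq:Theta}
 \Theta=\frac{(-1)^{r+1}}{|G|}\;w\partial_w\,\bar w\partial_{\bar w}\Big|_{w=1}\ \sum_{\beta,\beta'\in G}\prod_{i=1}^rZ_{(\beta_i,\beta'_i)},
\end{equation}
with $N=N_i$ in the $i$-th factor. The sign corresponds to the geometric convention, in which a class of type $(p,q)$ has $(-1)^F=(-1)^{p+q}$, $F_L=p-d/2$ and $F_R=q-d/2$. Formula \eqref{eq:Theta} is all that we use from field theory.

At $w=1$ one has $I_{j,k}=\epsilon(j,k)$, and $w\partial_wI_{j,k}$ equals
\[
 \mathcal G(j,k)=g_\sw(j,k)+\sum_{mn>0}\sgn(m)\,q^{Nmn}.
\]
This function of $(j,k)$ is symmetric and odd, as is every $g_\phi$. Let $[g,g']_u$ be the expression obtained from $Z_u$ by putting $g$ and $g'$ in place of the two copies of $I$. For $g,g'$ symmetric and odd, finite Fourier inversion gives
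\begin{equation}\label{eq:brackets}
\begin{gathered}
 {}[\epsilon,\epsilon]_u=N\delta(u_1)\delta(u_2)-1,\qquad
 [g,\epsilon]_u=\widehat g(u),\qquad [\epsilon,g']_u=-\overline{\widehat{g'}(u)},\\
 [g,g']_u=\frac1{2N}\sum_{v\in C_N^2}\ee\bigl(N(u_1v_2-u_2v_1)\bigr)\,\widehat g(v)\,\overline{\widehat{g'}(v-u)}.
\end{gathered}
\end{equation}

\subsection{Evaluation of the modular integral}
A family of functions $(f_u)_{u\in C_N^2}$ is called \emph{covariant of weight $k$} if $f_u|_k\,\mathsf g=f_{u\mathsf g}$ for all $\mathsf g\in\mathrm{SL}_2(\ZZ)$. Put $E_u=\widehat{\mathcal G}(u)$.

\begin{lemma}\label{lem:eis}
The family $E_u$ is covariant of weight one. There is a smooth covariant family $\widetilde E_u$ of weight one such that $\partial_{\bar\tau}\widetilde E_u=\frac i{2\tau_2}\overline{E_u}$, and such that, up to an exponentially small error as $\tau_2\to\infty$,
\[
 \widetilde E_u\approx\overline{\widehat{g_\phi}(u)},\qquad\text{where }\phi=\ell+\log(4\pi e^{\gamma_0}\tau_2)\,\sw .
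\]
\end{lemma}

\begin{proof}
Consider Hecke's series
\[
 E_u(\tau,s)=\frac i{2\pi}\sum_{0\neq(m,n)\in u+\ZZ^2}\frac{\tau_2^s}{(m\tau+n)|m\tau+n|^{2s}},
\]
continued analytically to $s=0$. It is covariant of weight one, and its classical Fourier expansion at $s=0$ is that of $E_u$. For real $s$, termwise differentiation gives $\partial_{\bar\tau}E_u(\tau,s)=\frac{is}{2\tau_2}\overline{E_u(\tau,s)}$. Hence
\[
 \widetilde E_u=-\partial_sE_u(\tau,s)|_{s=0}+\log(\pi e^{\gamma_0}N)E_u
\]
satisfies the differential equation. Its non-constant Fourier terms decay exponentially, so it remains to find the constant term.

If $u_1\neq0$, Poisson summation shows that the constant term of $E_u(\tau,s)$ is
\[
 \frac{\Gamma(s+\frac12)}{2\sqrt\pi\,\Gamma(s+1)}\,\tau_2^{-s}\bigl(\zeta(2s,u_1)-\zeta(2s,1-u_1)\bigr).
\]
By Lerch's formula, its derivative at $0$ is $\log\gamma(u_1)-\sw(u_1)\log(4\tau_2)$. So $\widetilde E_u\approx\phi(u_1)$.

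If $u_1=0$, only the row $m=0$ contributes to the constant term. Hurwitz's functional equation turns it into
\[
 \frac12(2\pi N)^{2s}\tau_2^s\,\Gamma(1-2s)\frac{\sin\pi s}{\pi s}\sum_{j\neq0}\ee(Nju_2)\bigl(\zeta(-2s,j)-\zeta(-2s,1-j)\bigr).
\]
The derivative at $0$ is $\sum_{j\ne0}\ee(Nju_2)\bigl(\sw(j)\log(4\pi^2N^2e^{2\gamma_0}\tau_2)-\log\gamma(j)\bigr)$. So $\widetilde E_u\approx-\sum_j\ee(Nju_2)\phi(j)$. As $\phi$ is odd, both values agree with the statement.
\end{proof}

\begin{theorem}\label{thm:cft}
The worldsheet torsion of the Gepner model is given by
\[
 \log\TT=\sum_{\Pc_\emptyset}\sg\,Q\cdot\bigl(\ell(\alpha)+\ell(\beta)\bigr)
 =\sum_{\Pc_\emptyset}\sg\bigl(\sw(\alpha)\ell(\alpha)-\sw(\beta)\ell(\beta)\bigr).
\]
\end{theorem}

\begin{proof}
By the Leibniz rule, \eqref{eq:Theta} is a sum of averaged products $\prod_i[g_i,g'_i]$, in which one $g_i$ and one $g'_i$ equal $\mathcal G$ and all the others equal $\epsilon$. By \eqref{eq:brackets}, each of these has the form $\sum c(u,v)E_u\overline{E_v}$, with $c$ invariant under the diagonal action of $\mathrm{SL}_2(\ZZ)$. Let $\Psi$ be obtained from $\Theta$ by replacing every $\overline{E_v}$ by $\widetilde E_v$. Then $\Psi\,d\tau$ is invariant under $\mathrm{SL}_2(\ZZ)$, and
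\[
 d(\Psi\,d\tau)=-\Theta\,\frac{d\tau_1\wedge d\tau_2}{\tau_2}.
\]
By Stokes' theorem, the integral in \eqref{eq:defT} equals $\int_0^1\Psi(\tau_1+iY)\,d\tau_1$.

By Lemma \ref{lem:eis} and \eqref{eq:brackets}, this is, up to $o(1)$, the same sum of products with $\mathcal G$ replaced by $g_\sw$ in the first slot and by $g_\phi$ in the second, where $\tau_2=Y$ in $\phi$. Let $g\in\{\epsilon,g_\sw\}$ and $g'\in\{\epsilon,g_\phi\}$. Directly from its definition, $[g,g']_u$ equals $\sum_j\ee(Nju_2)g(j,0)g'(j,0)$ if $u_1=0$, and $g(0,u_1)g'(u_1,0)$ otherwise. In other words $[g,g']=\widehat h$, where $h(a,b)$ is $\epsilon(a,b)$, multiplied by $\sw(a)-\sw(b)$ if $g=g_\sw$ and by $\phi(a)+\phi(b)$ if $g'=g_\phi$. By \eqref{eq:orth}, the integral is
\[
 -\sum_{\Pc_\emptyset}\sg\,Q\cdot\bigl(\phi(\alpha)+\phi(\beta)\bigr)+o(1).
\]
This gives the first formula. The second follows from the symmetry $\beta\mapsto-\beta$.
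\end{proof}

\subsection{Relations from modular forms of weight two}
The first identity below is the relation of Libgober--Wood \cite{LW}. The second is an analogue attached to a single factor of the tensor product.

\begin{proposition}\label{prop:weight2}
We have $\sum_{\Pc_\emptyset}\sg Q^2=d\chi/12$. For each $i$,
\begin{multline}\label{eq:local}
 \sum_{\Pc_\emptyset,\ \alpha_i\neq0}\sg\Bigl(Q^2-\frac{d-2}{12}\Bigr)
 -\sum_{\Pc_{\{i\}}}\sg\Bigl(Q^2-\frac{d+1}{12}\Bigr)-\frac\chi{12}\\
 =\sum_{\Pc_\emptyset}\sg\,Q\cdot\bigl(\sw(\alpha_i)+\sw(\beta_i)\bigr).
\end{multline}
\end{proposition}

\begin{proof}
Say that a function $h(a,b)$ on $C_N^2$ has \emph{weight} $k$ if $\widehat h$ is the constant term of a covariant family of holomorphic modular forms of weight $k$. If the weights of $h_1,\ldots,h_r$ add up to $2$, then \eqref{eq:orth} is the constant term of a modular form of weight $2$ and level one, and so it vanishes.

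The functions $\delta(a)$ and $\delta(b)$ have weight $0$, and $g_\sw$ has weight $1$. With $B_2$ the second Bernoulli polynomial, put
\[
 h_*(a,b)=\delta(a)B_2(b)-\frac{\delta(b)}{6N}.
\]
It has weight $2$: take $0$ for $u=0$, and $1/\pi i$ times the logarithmic derivative of the Siegel unit of index $u$ otherwise. Exchanging $a$ and $b$ preserves the weight, because it replaces $\widehat h$ by its symplectic Fourier transform. Using $\sw^2=B_2+\frac1{12}-\frac14\delta$, we find
\[
 \epsilon\cdot(\sw(a)-\sw(b))=g_\sw,\qquad
 \epsilon\cdot\Bigl((\sw(a)-\sw(b))^2-\frac{1-2/N}{12}\Bigr)=h_*(b,a)-h_*(a,b).
\]
These have weights $1$ and $2$. Since $\sum_i(1-2/N_i)=d$, expanding $Q^2$ proves the first identity.

Now fix $i$. Let $Q'$ be $Q$ without its $i$-th term, and set
\[
 \Pi_n(h)=\sum_{G^\vee\times G}h(\alpha_i,\beta_i)\,Q'^{\,n}\prod_{l\neq i}\bigl(-\epsilon(\alpha_l,\beta_l)\bigr).
\]
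The same argument shows that
\[
 \Pi_0(h_*)=\Pi_1(g_\sw)=0,\qquad \Pi_2(\delta(b))=\Bigl(\frac{d-1}{12}+\frac1{6N_i}\Bigr)\Pi_0(\delta(b)).
\]
We also have $\chi=-\Pi_0(\epsilon)$. The left side of \eqref{eq:local} is
\[
 -\Pi_2(\delta(b))-2\Pi_1(\delta(b)\sw(a))-\Pi_0\Bigl(\delta(b)\bigl(\sw(a)^2-\tfrac{d-2}{12}-\tfrac14\delta(a)\bigr)-\tfrac1{12}\epsilon\Bigr),
\]
and the right side is
\[
 -\Pi_1\bigl(\delta(b)\sw(a)-\delta(a)\sw(b)\bigr)-\Pi_0\bigl(\delta(b)\sw(a)^2+\delta(a)\sw(b)^2\bigr).
\]
The right side minus the left side is therefore
\[
 \Pi_2(\delta(b))+\Pi_1(g_\sw)-\Pi_0(\delta(a)B_2(b))-\tfrac{d-1}{12}\Pi_0(\delta(b))=-\Pi_0(h_*)=0.\qedhere
\]
\end{proof}

\section{The BCOV invariant and Riemann--Roch over the integers}\label{sec:arr}
We now turn to the manifold $X$ attached to $G$. We construct a model over $\ZZ$ and express $\htau(X)$ through the exterior powers of its cotangent complex.

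\subsection{The BCOV invariant}
Fix a K\"ahler metric $h$ on $X$, invariant under complex conjugation. As in \cite[\S2]{EFM22}, its K\"ahler form is $\omega=\frac i{2\pi}\sum h_{j\bar k}dz_j\wedge d\bar z_k$, and $L^2$ norms $\|\cdot\|$ are taken against $\omega^d/d!$. For a holomorphic volume form $\Omega$, put
\[
 T=\prod_{p,q}(\det\Delta^{p,q}_{\bar\partial})^{(-1)^{p+q}pq},\qquad
 \log A=-\frac1{12}\int_X\log\frac{|\Omega|_h^2}{\|\Omega\|^2}\;c_d(T_X,h).
\]
Let $v_k$ be the logarithm of the covolume of $(2\pi)^{k/2}H^k(X,\ZZ)/\text{torsion}$. The definition of the BCOV invariant reads
\begin{equation}\label{eq:deftau}
 \log\htau(X)=\log(AT)+\sum_k(-1)^kk\,v_k.
\end{equation}
The pairing $(2\pi)^{-d}\int_X$ identifies $H^{2d-k}$ isometrically with the dual of $H^k$, so $v_k+v_{2d-k}=0$. A primitive class $\eta$ of type $(p,d-p)$ has $\|\eta\|^2=(2\pi)^{-d}|\int_X\eta\wedge\bar\eta|$.

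\subsection{The integral model}
Let $\Nb,\Mb\subset\QQ^r$ be the inverse images of $G$ and $G^\vee$. These lattices are dual for the pairing $\sum N_im_in_i$. The \emph{degree} of a vector is the sum of its coordinates, that is, its pairing with $J$. Let $M\subset\Mb$ be the sublattice of degree $0$.

The resolution $X$ is given by a projective subdivision $\Sigma$ of the union of the faces $\RR^I_{\geq0}$, $|I|\leq d$, of the positive orthant. Each cone of $\Sigma$ is generated by vectors of degree $1$ that form part of a basis of $\Nb$. The image of $\Sigma$ in $\Nb/\ZZ J$ defines a smooth toric scheme $\Vc$ over $\ZZ$, with character lattice $M$. The monomials $y_i=x_i^{N_i}$ are anticanonical sections. They define a projective toric morphism $\varpi$ from $\Vc$ to the complement of the coordinate points in $\PP^{r-1}_\ZZ$.

Let $\Xc\subset\Vc$ be the divisor of $f=\sum y_i$. It is a flat projective local complete intersection over $\ZZ$, and $\Xc_\CC=X$. With $\Nc=\varpi^*\Oc(-1)|_\Xc$, its cotangent complex is $\LL=[\Nc\to\Omega^1_\Vc|_\Xc]$, and
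\[
 \Lambda^p\LL=\bigl[\Nc^p\to\Nc^{p-1}\otimes\Omega^1_\Vc\to\cdots\to\Omega^p_\Vc|_\Xc\bigr],
\]
with differential $df\wedge$ and last term in degree $0$. Over $\CC$ this complex resolves $\Omega^p_X$. The line bundle $\det\LL$ is trivialized by the residue $\Omega$ of $(x_1\cdots x_r/f)\cdot\mathrm{vol}$, where $\mathrm{vol}$ is the logarithmic volume form given by a generator of $\Lambda^{r-1}M$.

We equip $\det R\Gamma(\Xc,\Lambda^p\LL)$ with the $L^2$ metric, and put
\[
 \xi_p=(-1)^p\,\widehat{\deg}\det R\Gamma(\Xc,\Lambda^p\LL),\qquad 0\leq p\leq d+1.
\]
Here $\widehat{\deg}$ is minus the logarithm of the norm of a generator. The complex $\Lambda^{d+1}\LL$ has torsion cohomology, and $\xi_{d+1}$ plays the role of a logarithmic discriminant.

\subsection{The arithmetic Riemann--Roch theorem}
We use \cite[Thm.~7]{GS} in the case of local complete intersections, where only the generic fiber has to be smooth. For a hermitian vector bundle $\overline E$ on $\Xc$, it states that the arithmetic degree of $\det R\Gamma(\Xc,E)$ with its Quillen metric is
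\[
 \widehat{\deg}\bigl(\widehat{\ch}(\overline E)\,\widehat{\Td}(\overline\LL{}^\vee)\bigr)-\frac12\int_X\ch(E)\Td(T_X)R(T_X).
\]
The class $R$ is the additive genus of an odd power series. By additivity the formula applies to a bounded complex together with a hermitian bundle that it resolves over $\CC$, the characteristic classes being corrected by Bott--Chern classes.

\begin{proposition}\label{prop:arr}
Put $\kappa=(d+1)(9d+2)/24$. Then $\xi_p+\xi_{d-p}=\xi_{d+1}$ for $0\leq p\leq d$, and
\[
 \log(AT)=2\sum_{p=0}^dp\,\xi_p-2\kappa\,\xi_{d+1}+\frac{\chi(X)}{12}\log\|\Omega\|^2.
\]
\end{proposition}

\begin{proof}
For a virtual bundle $V$ of rank $d$, let $\Phi_p$ be the part of degree $d+1$ of $(-1)^p\ch(\lambda^pV)\Td(V^\vee)$. It is a universal polynomial in the classes $c_i=c_i(V^\vee)$, $i\leq d+1$. We claim that
\begin{equation}\label{eq:universal}
 \Phi_p+\Phi_{d-p}=\Phi_{d+1},\qquad \sum_{p=0}^dp\,\Phi_p=-\frac1{12}c_1c_d+\kappa\,\Phi_{d+1}.
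\end{equation}
Modulo $c_{d+1}$ we may assume that $V$ is a vector bundle. Then $\Phi_{d+1}=0$, the first identity follows by changing the signs of the Chern roots, and the second is the identity used in \cite[proof of Thm.~2.3]{EFM22}.

It remains to test a class $V$ with $\ch V=d+\theta$, where $\theta$ has degree $d+1$. Then $\Td(V^\vee)=1+\lambda\theta$, with $\lambda=0$ for $d$ even, and $\ch\lambda_{-t}V=(1-t)^d(1-\theta\sum_{k\geq1}k^dt^k)$. Hence
\[
 \Phi_p=\theta\Bigl(\lambda(-1)^p\binom dp-\sum_{j<p}\mathsf A_j\Bigr),
\]
where $\mathsf A_j$ is the number of permutations of $d$ letters with $j$ descents. The number of descents is symmetric about its mean $(d-1)/2$ and has variance $(d+1)/12$. The symmetry gives the first identity. The second follows from
\[
 \frac{d(d+1)}2-\frac1{d!}\sum_j\frac{j(j+1)}2\,\mathsf A_j=\frac{d(d+1)}2-\frac{d^2-1}8-\frac{d+1}{24}=\kappa.
\]

We apply Riemann--Roch to $\Lambda^p\LL$, with the metric induced by $h$ on $\Omega^p_X$. Its arithmetic Chern character is the universal polynomial $\ch\circ\lambda^p$ in that of $\overline\LL$. Indeed, the two Bott--Chern classes involved transgress the same form, are functorial in the conormal sequence, and vanish when it splits orthogonally; so they agree, by the uniqueness argument of \cite[\S1(f)]{BGS}. Thus \eqref{eq:universal} holds for the arithmetic classes.

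In the sum of the formulas for $p$ and $d-p$, the analytic torsions cancel by Serre duality, and the $R$-terms cancel because $R$ is odd. This gives the first assertion. In the weighted sum the $R$-term vanishes, because $\sum(-1)^pp\ch(\Omega^p_X)\Td(T_X)$ starts in degree $d-1$ and $c_1(X)=0$. Since $\Omega$ trivializes $\det\LL$, the class $\widehat c_1(\overline\LL)$ is represented by $(0,-\log|\Omega|_h^2)$. We obtain
\[
 \sum_pp\,\xi_p-\frac12\log T=-\frac1{24}\int_X\log|\Omega|_h^2\;c_d(T_X,h)+\kappa\,\xi_{d+1},
\]
which is the second assertion.
\end{proof}

Put $\nu=(2-d)/12$ for $d$ even and $\nu=(2-d)/12-1/4$ for $d$ odd. Using the first assertion to eliminate the $\xi_p$ with $p\leq d/2$, we deduce from \eqref{eq:deftau} that
\begin{equation}\label{eq:tau-xi}
 \log\htau(X)=2\sum_{d/2<p\leq d}(2p-d)(\xi_p-\xi_{d+1})-\nu\,\xi_{d+1}+\sum_k(-1)^kk\,v_k+\frac{\chi(X)}{12}\log\|\Omega\|^2.
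\end{equation}

\section{The Hodge lattices of the Fermat quotients}\label{sec:lattices}
This section evaluates \eqref{eq:tau-xi} along the toric stratification. On each stratum we compare the cohomology of $\Lambda^p\LL$ with a lattice pulled back from a hyperplane complement, whose periods are $\Gamma$ values.

\subsection{The strata}
For $K,I\subset[r]$, let $G^\vee_K$ and $G_I$ be the subgroups of elements supported in $K$ and $I$. Denote their orders by $a_K$ and $b_I$, and write $a_\alpha=a_{\supp\alpha}$. Since $G^\vee_K$ is the annihilator of the projection of $G$ to the coordinates in $K$,
\begin{equation}\label{eq:duality}
 a_K\,|G|=b_{K^c}\prod_{i\in K}N_i.
\end{equation}
For $|K|\geq2$, let $H_K\subset\PP^{|K|-1}_\ZZ$ be the hyperplane $\sum_{i\in K}y_i=0$, and let $H_K^\circ$ be its intersection with the torus. The lattice $M_K=M\cap\QQ^K$ contains $\ZZ_0^K=M\cap\ZZ^K$ with quotient $G_K^\vee$. It defines a covering $Y_K\to H^\circ_K$ of degree $a_K$.

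For $\sigma\in\Sigma$, let $\RR^I_{\geq0}$ be the smallest face containing $\sigma$. We put $I(\sigma)=I$, $K=K(\sigma)=I^c$ and $e=|I|-\dim\sigma$. Let $\Vc_\sigma$ be the closure of the orbit of $\sigma$, let $D_\sigma$ be its toric boundary, and put $\Xc_\sigma=\Xc\cap\Vc_\sigma$. The character lattice of the orbit splits as $M_\sigma=M_K\oplus M''$, with $M''$ of rank $e$. The corresponding open stratum of $X$ is $Y_\sigma\simeq Y_K\times\Gm^e$. Counting the interior lattice points of $\RR^I_{\geq0}$ by degree gives the familiar identity
\begin{equation}\label{eq:mckay}
 \sum_{I(\sigma)=I}(t-1)^{|I|-\dim\sigma}=\sum_{\beta\in G_I}t^{|\beta|}.
\end{equation}

Filter $\Omega_\Vc^j$ by the kernels of the restrictions to the orbit closures of given dimension. In toric coordinates one sees that the graded pieces are the sheaves $\Lambda^jM_\sigma\otimes\Oc_{\Vc_\sigma}(-D_\sigma)$. As $f$ is a non-zero-divisor on each of them, $\Lambda^p\LL$ has a filtration with graded pieces
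\begin{equation}\label{eq:graded}
 \Lambda^p\bigl[\Nc\xrightarrow{\ df\ }M_\sigma\otimes\Oc_{\Xc_\sigma}\bigr](-D_\sigma).
\end{equation}
Over $\CC$, the resulting spectral sequence is $\Gr^p_F$ of the spectral sequence of mixed Hodge structures $\bigoplus_\sigma H_c^\bullet(Y_\sigma)\Rightarrow H^\bullet(X)$. The diagonalizable group with character group $G^\vee$ acts on everything. We indicate eigenspaces by a subscript $\alpha\in G^\vee$.

\subsection{Standard lattices and their periods}
On $\Xc_\sigma$, the form $df=\sum_{i\in K}y_i\,d\log y_i$ has coefficients in the sublattice $\ZZ^K_0\oplus M''$, which has index $a_K$ in $M_\sigma$. With respect to this sublattice it vanishes nowhere, and its cokernel is the vector bundle
\[
 \Ec_\sigma=\varpi^*\Omega^1_{H_K}(\log)\oplus(M''\otimes\Oc).
\]
For $\alpha\in G_K^\vee$, let $m=|\alpha|+|K|-\#\alpha$ be the degree of the monomial $y^\alpha$ whose exponents are chosen in $(0,1]^K$. Toric vanishing and duality give $R\varpi_*\Oc_{\Vc_\sigma}(-D_\sigma)=\bigoplus_\alpha y^\alpha\Oc(-m)[-e]$. Therefore
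\[
 R\Gamma\bigl(\Xc_\sigma,\Lambda^\bullet\Ec_\sigma(-D_\sigma)\bigr)=\bigoplus_{\alpha\in G_K^\vee}R\Gamma\bigl(H_K,\Omega^\bullet_{H_K}(\log)(-m)\bigr)\otimes\Lambda^\bullet M''[-e].
\]
We call its cohomology the \emph{standard lattice} of $\Gr_FH^\bullet_c(Y_\sigma)$.

\begin{lemma}\label{lem:standard}
Put $n=|K|-2$.
\begin{enumerate}
\item For $\alpha=0$, the standard lattice in Hodge degree $p$ is the pullback of $(2\pi i)^p$ times the weight $2p$ part of $H_c^\bullet(H_K^\circ\times\Gm^e,\ZZ)$.
\item For $\alpha\neq0$, the standard lattice of $H^\bullet_c(Y_K)_\alpha$ is free of rank one. Its generator $\omega_{\alpha,K}$ has degree $n$ and Hodge degree $\#\alpha-1-|\alpha|$.
\item If $\emptyset\neq\supp\alpha\subsetneq K$, the connecting maps of the stratification make $\bigoplus_{\supp\alpha\subset K'\subset K}\ZZ\,\omega_{\alpha,K'}$ an exact complex.
\item If $\supp\alpha=K$, the class $\omega_\alpha=\omega_{\alpha,K}$ has weight $n$. Its conjugate is $\Gamma_\alpha\omega_{-\alpha}$ up to a factor of modulus one, and $(2\pi)^{-n}|\int_{Y_K}\omega_\alpha\wedge\overline{\omega_\alpha}|=a_K\Gamma_\alpha$.
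\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the lattice is Serre dual to the lattice of integral logarithmic forms. Up to powers of $2\pi i$, these form the integral cohomology of $H_K^\circ\times\Gm^e$.

For (2), we have $H_K\simeq\PP^n_\ZZ$ and $\Omega^1_{H_K}(\log)\simeq T_{H_K}(-1)$. So $\Omega^p_{H_K}(\log)(-m)\simeq\Omega^{n-p}_{H_K}(n+1-p-m)$. Since $1\leq m\leq n+1$, Bott's formula shows that this bundle is acyclic unless $p=n+1-m$. In that case its cohomology is $\ZZ$, in degree $m-1$.

For (3), put $S=\supp\alpha$ and let $D_S\subset H_K$ be the union of the coordinate hyperplanes indexed by $S$. The complex computes the cohomology of $\Omega^p_{H_K}(\log D_S)(-|\alpha|)$, filtered along the remaining hyperplanes. Now $\Omega^1_{H_K}(\log D_S)\simeq\Oc^{|S|-1}\oplus\Oc(-1)^{n+1-|S|}$ and $1\leq|\alpha|\leq|S|-1$. Our sheaf is thus a sum of line bundles $\Oc(-j)$ with $1\leq j\leq n$, and is acyclic.

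For (4), the character $\alpha$ does not occur in the smaller strata. So $\omega_\alpha$ is a class on the normalization of $H_K$ in $Y_K$, which is a quotient of a smooth Fermat hypersurface $\sum z_i^N=0$, with $y_i=z_i^N$. This proves the claim on the weight. The generator $\omega_\alpha$ is obtained from $y^\alpha$ by the $m-1$ connecting maps of the Koszul complex of $df\wedge$. On forms with a pole of order $k$, the leading term of the exterior derivative is $-k\,(df/f)\wedge$. As in \cite{CG}, it follows that $\pm\omega_\alpha$ is the residue of
\[
 (m-1)!\;y^\alpha f^{-m}\,\iota\Bigl(\bigwedge_{i\in K}\frac{dy_i}{y_i}\Bigr),
\]
where $\iota$ is the contraction with $\sum y_i\partial_{y_i}$. Integrate $y^\alpha e^{-f}\bigwedge dy_i/y_i$ over the product of the chains $\ee(1/N)\RR_{\geq0}-\RR_{\geq0}$ in the variables $z_i$. The result is $\prod(\ee(\alpha_i)-1)\Gamma(\alpha_i)$. In polar coordinates, this is the period of the displayed form on the cycle that the chain cuts out of $\{f=1\}$. That cycle is a tube over a rational cycle of the hypersurface, independent of $\alpha$. Comparing the periods of $\overline{\omega_\alpha}$ and $\omega_{-\alpha}$ on it gives the ratio $\Gamma_\alpha$. Finally, $\omega_\alpha$ and $\omega_{-\alpha}$ are Serre dual generators on $H_K$. Hence $(2\pi)^{-n}|\int_{Y_K}\omega_\alpha\wedge\omega_{-\alpha}|$ is the degree $a_K$ of the covering.
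\end{proof}

We record three consequences. First, $\Omega=\pm\omega_J/|G^\vee|$, so that
\begin{equation}\label{eq:Omega}
 \|\Omega\|^2=\Gamma_J/|G^\vee|.
\end{equation}
Second, the polynomial $P_K(t)=\sum_{p,k}(-1)^k\dim\Gr_F^pH_c^k(Y_K)\,t^p$ satisfies
\begin{equation}\label{eq:PK}
 tP_K(t)=(t-1)^{|K|-1}+(-1)^{|K|}\sum_{\alpha\in G_K^\vee}t^{|\alpha|}.
\end{equation}
Third, $\chi(X)=\sum_{|K|\geq2}(-1)^{|K|}a_Kb_{K^c}$. By \eqref{eq:duality}, the omitted terms with $|K|\leq1$ add up to $|G|(1-\sum1/N_i)=0$. Inclusion--exclusion then gives $\chi(X)=\chi$.

\subsection{The contribution of the bad primes}
Define $\xi'_p$ like $\xi_p$, with $\det R\Gamma(\Xc,\Lambda^p\LL)$ replaced by the product of the determinants of the standard lattices in Hodge degree $p$. In particular $\xi'_{d+1}=0$. Introduce the polynomials
\[
 L(t)=\sum_\sigma(t-1)^eP_{K(\sigma)}(t)\log a_{K(\sigma)},\qquad
 R(t)=\sum_\sigma(t-1)^{d-\dim\sigma}\log a_{K(\sigma)},
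\]
and denote their coefficients by $L_j$ and $R_j$.

\begin{lemma}\label{lem:index}
For $0\leq p\leq d+1$ we have $\xi_p=\xi'_p-\sum_{j<p}L_j$.
\end{lemma}

\begin{proof}
Let $k$ be the rank of $M_\sigma$. The $j$-th exterior power of a sublattice of index $a_K$ has index $a_K^{\binom{k-1}{j-1}}$. Passing from $\ZZ_0^K\oplus M''$ to $M_\sigma$ in \eqref{eq:graded} therefore increases the arithmetic degree of the determinant of cohomology by
\[
 \log a_K\sum_{j\leq p}(-1)^{p-j}\binom{k-1}{j-1}\chi\bigl(\Xc_{\sigma,\CC},\Nc^{p-j}(-D_\sigma)\bigr).
\]
In $K$-theory, $t(1+t)^{k-1}/(1+t\Nc)=\frac t{1+t}\lambda_t(\Ec_\sigma)$. Replacing $t$ by $-t$ and summing over $\sigma$, we find that $\xi_p-\xi'_p$ is the coefficient of $t^p$ in $-\frac t{1-t}L(t)$.
\end{proof}

\subsection{The Chowla--Selberg formula}
For $(\alpha,\beta)\in\Pc_F$, put
\[
 \mu(\alpha,\beta)=\sum_{\supp\alpha\,\subset\,K\,\subset\,\supp\alpha\,\cup\,F}(-1)^{|K|}\log a_K.
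\]
For an integer $j$, let $\varphi(j)=\nu+2\sum_{d/2<p\leq j}(2p-d)$. Let $W_F(Q)$ be the mean of the two numbers $\varphi(\frac{d-|F|}2\pm Q)$, diminished by $|Q|$ when $F=\emptyset$. Summing the arithmetic progression gives, for either parity of $d$,
\begin{equation}\label{eq:W}
 W_\emptyset(Q)=Q^2-\frac{d-2}{12},\qquad W_{\{i\}}(Q)=Q^2-\frac{d+1}{12}.
\end{equation}
The \emph{defect} $\rho(X)$ is defined by
\begin{multline}\label{eq:defect}
 \log\rho(X)=2\sum_{d/2<p\leq d}(2p-d)(\xi'_p+R_p)+\sum_k(-1)^kk\,v_k\\
 +\sum_{\Pc_\emptyset}\sg\bigl(\sw(\alpha)\log\Gamma_\alpha+|Q|\log a_\alpha\bigr).
\end{multline}

\begin{theorem}\label{thm:geom}
We have
\[
 \log\frac{\htau(X)}{\rho(X)}=\frac\chi{12}\log\frac{\Gamma_J}{|G^\vee|}-\sum_{\Pc_\emptyset}\sg\,\sw(\alpha)\log\Gamma_\alpha+\sum_F\sum_{\Pc_F}\mu(\alpha,\beta)\,W_F(Q).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:tau-xi}, \eqref{eq:Omega} and Lemma \ref{lem:index},
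\[
 \log\htau(X)=2\sum_{d/2<p\leq d}(2p-d)\xi'_p+\sum_k(-1)^kk\,v_k+\frac\chi{12}\log\frac{\Gamma_J}{|G^\vee|}+\sum_j\varphi(j)L_j.
\]
Since $a_K=1$ for $|K|\leq1$, equations \eqref{eq:mckay} and \eqref{eq:PK} give
\[
 tL(t)=(t-1)R(t)+\sum_{\Pc}\mu(\alpha,\beta)\,t^{|\alpha|+|\beta|}.
\]
Apply the linear form $t^{j+1}\mapsto\varphi(j)$. The first term becomes $2\sum_{p>d/2}(2p-d)R_p$. On $\Pc_F$ we have $|\alpha|+|\beta|-1=\frac{d-|F|}2-\sw(\alpha)-\sw(\beta)$, and $\mu$ depends only on the supports. Averaging over the signs of $\alpha$ and $\beta$, the second term becomes
\[
 \sum_F\sum_{\Pc_F}\mu\,W_F(Q)+\sum_{\Pc_\emptyset}\sg|Q|\log a_\alpha.
\]
Comparison with \eqref{eq:defect} ends the proof.
\end{proof}

\section{Integral cohomology and the defect}\label{sec:defect}
We prove that the defect is rational, and we compute it for threefolds and for the Fermat pair. We write the determinant of the standard lattices in Hodge degree $p$ as $\bigotimes_qs_{p,q}^{(-1)^q}$, with $s_{p,q}\in\det H^q(\Xc_\QQ,\Omega^p)$. Thus $\xi'_p=-\sum_q(-1)^{p+q}\log\|s_{p,q}\|$.

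\subsection{Rationality}
\begin{proposition}\label{prop:rational}
The defect $\rho(X)$ is a rational number.
\end{proposition}

\begin{proof}
Write $\equiv$ for congruence modulo $\log\QQ_{>0}$. We have $R_p\equiv L_p\equiv0$. The terms $|Q|\log a_\alpha$ of \eqref{eq:defect} come in equal pairs and $2Q\in\ZZ$, so their sum is $\equiv0$. By Proposition \ref{prop:arr} and Lemma \ref{lem:index}, $\xi'_p\equiv-\xi'_{d-p}$. The first line of \eqref{eq:defect} is therefore congruent to
\begin{equation}\label{eq:rat}
 2\sum_pp\,\xi'_p+\sum_k(-1)^kkv_k
 =\sum_k(-1)^kk\Bigl(v_k-\sum_{p+q=k}\log\|s_{p,q}\|\Bigr)-\sum_{p>q}(-1)^{p+q}(p-q)\log\frac{\|s_{p,q}\|}{\|s_{q,p}\|}.
\end{equation}
Hard Lefschetz provides a non-degenerate $(-1)^k$-symmetric form on $H^k$. It takes rational values on de Rham cohomology, and values in $(2\pi i)^{-k}\QQ$ on Betti cohomology. Taking its determinant for $k$ even and its Pfaffian for $k$ odd shows that each term of the first sum on the right is $\equiv0$.

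Let $\alpha\neq0$. By Lemma \ref{lem:standard}(2,3), each $H^\bullet_c(Y_\sigma)_\alpha$ is a sum of Tate twists of the line $\CC\omega_\alpha$, compatibly with conjugation and with the de Rham $\QQ$-structures. Hence $p-q=2\sw(\alpha)$ on $H^{p,q}(X)_\alpha$. Taking determinants in the spectral sequence, Lemma \ref{lem:standard}(4) gives
\[
 \log\|s_{p,q}\|-\log\|s_{q,p}\|\equiv\sum_\alpha h^{p,q}_\alpha\log\Gamma_\alpha .
\]
The Euler characteristic of $H^\bullet(X)_\alpha$ is $\sum_{K\supset\supp\alpha}(-1)^{|K|}b_{K^c}$. This is $\sg$ times the number of $\beta$ with $(\alpha,\beta)\in\Pc_\emptyset$. So \eqref{eq:rat} is congruent to $-\sum_{\Pc_\emptyset}\sg\sw(\alpha)\log\Gamma_\alpha$, and $\log\rho(X)\equiv0$.
\end{proof}

For the exact computations we need a topological fact. By Hattori's theorem \cite{Hattori}, the inclusion of $H_K^\circ$ in its torus is, up to homotopy, the inclusion of the skeleton of dimension $|K|-2$. Passing to coverings, the Gysin map identifies $H_c^{d+p}(Y_{[r]},\ZZ)$ with $\Lambda^{p+1}M$ for $p>0$. By Lemma \ref{lem:standard}(1), the standard lattice corresponds, up to the factor $(2\pi i)^p$, to the sublattice $\Lambda^{p+1}\ZZ_0^{[r]}$. Its index is
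\begin{equation}\label{eq:open-index}
 |G^\vee|^{\binom dp}.
\end{equation}

\subsection{Threefolds}
Let $a_K^\circ$ and $b_I^\circ$ be the numbers of elements of $G^\vee$ and $G$ whose supports are exactly $K$ and $I$.

\begin{proposition}\label{prop:threefold}
If $d=3$, then
\[
 \log\rho(X)=\frac12\sum_{|K|=2}b^\circ_{K^c}\log a_K-\frac12\sum_{|I|=2}a^\circ_{I^c}\log b_I-2\log|H_1(X,\ZZ)|.
\]
\end{proposition}

\begin{proof}
In Hodge degree $3$ only the open stratum contributes, through $\omega_J$ and $H_c^6$. So $h^{3,1}=h^{3,2}=0$, and the first line of \eqref{eq:defect} is $6(\xi_3'+v_6+R_3)+2(\xi_2'+v_4+R_2)$. As $R_3=\log|G^\vee|$, Lemma \ref{lem:standard}(4) and \eqref{eq:open-index} give
\[
 6(\xi_3'+v_6+R_3)=3\log(a_J\Gamma_J).
\]
In Hodge degree $2$ we distinguish according to $\#\alpha$.

\smallskip\noindent\emph{Case $\#\alpha\geq4$.}
If $\#\alpha=5$, we get the classes $\omega_\alpha$ of type $(2,1)$, with squared norms $a_\alpha\Gamma_\alpha$. If $\#\alpha=4$, the standard lattices form an exact complex by Lemma \ref{lem:standard}(3), and contribute nothing.

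\smallskip\noindent\emph{Case $\#\alpha=3$.}
Only $|\alpha|=1$ contributes. Let $I$ be the complement of the support; there are $a^\circ_{I^c}/2$ such $\alpha$ for given $I$. The relevant strata correspond to the $b_I-1$ rays interior to $\RR^I_{\geq0}$. Their closures form a chain of ruled surfaces resolving a curve of $A_{b_I-1}$ singularities. Let $\mathsf C$ be the Cartan matrix, of determinant $b_I$. Pull $\omega_\alpha$ back to each surface, and push it forward to $X$ by $2\pi i$ times the Gysin map. The classes so obtained have Gram matrix $a_\alpha\Gamma_\alpha\mathsf C$. Restricting them to the surfaces shows that their matrix in the standard basis is $\pm\mathsf C$. So the standard generator of $\det H^{2,1}(X)_\alpha$ has squared norm $(a_\alpha\Gamma_\alpha)^{b_I-1}/b_I$.

\smallskip\noindent\emph{Case $\#\alpha\leq2$.}
These characters make up $H^4(X)$. The map $H^4_c(Y_{[r]})\to H^4(X)$ vanishes rationally for reasons of weight, so there is an exact sequence
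\[
 0\to H^4(X,\ZZ)/\text{torsion}\to\bigoplus_{\dim\sigma=1}H_c^4(Y_\sigma,\ZZ)\to H_c^5(Y_{[r]},\ZZ)\to H_1(X,\ZZ)\to0.
\]
We compare the two middle terms with the standard lattices divided by $(2\pi i)^2$. In $H_c^5$ the index is $|G^\vee|^3$. If $|K(\sigma)|\geq3$, then $Y_\sigma$ is connected and the index is $a_K$. If $|K|=2$, then $Y_\sigma$ has $a_K$ components. The standard basis consists of orthogonal vectors with entries of modulus one, so its determinant has modulus $a_K^{a_K/2}$. For such a $K$ there are $b^\circ_{K^c}/2$ rays. Since $R_2=-3\log|G^\vee|+\sum_{\dim\sigma=1}\log a_{K(\sigma)}$, we get
\[
 \log\|s_{2,2}\|-v_4=R_2+\sum_{|K|=2}\frac{b^\circ_{K^c}}2\Bigl(\frac{a_K}2-1\Bigr)\log a_K+\log|H_1(X,\ZZ)|.
\]

As $a_K=a_K^\circ+1$ for $|K|=2$, the three cases give
\begin{multline*}
 2(\xi'_2+v_4+R_2)=\sum_\alpha h_\alpha^{2,1}\log(a_\alpha\Gamma_\alpha)-\frac12\sum_{|I|=2}a^\circ_{I^c}\log b_I\\
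 -\frac12\sum_{|K|=2}b^\circ_{K^c}(a^\circ_K-1)\log a_K-2\log|H_1(X,\ZZ)|.
\end{multline*}
In the last sum of \eqref{eq:defect}, the pairs with $\#\alpha\in\{3,5\}$ contribute $-3\log(a_J\Gamma_J)-\sum_\alpha h_\alpha^{2,1}\log(a_\alpha\Gamma_\alpha)$. Those with $\#\alpha=2$ contribute $\frac12\sum_{|K|=2}a^\circ_Kb^\circ_{K^c}\log a_K$, and there are no other contributions. Adding up proves the proposition.
\end{proof}

\subsection{The Fermat pair}
Let now $N_i=N=r$ for all $i$.

\begin{proposition}\label{prop:fermat}
The Fermat hypersurface has defect $1$.
\end{proposition}

\begin{proof}
The characters $\alpha\neq0$ without full support contribute nothing, by Lemma \ref{lem:standard}(3). Those with full support give primitive classes of degree $d$ and squared norm $a_\alpha\Gamma_\alpha$. Their contribution to the first sum in \eqref{eq:defect} is $-(-1)^d\sum_{\sw(\alpha)>0}2\sw(\alpha)\log(a_\alpha\Gamma_\alpha)$, which cancels the last sum. Since $v_k+v_{2d-k}=0$, it remains to prove that
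\begin{equation}\label{eq:tate}
 \log\|s_{p,p}\|-v_{2p}=R_p\qquad(d/2<p\leq d),
\end{equation}
where $s_{p,p}$ is the determinant of the standard lattices for $\alpha=0$.

These lattices come from the filtration of the sheaf $\Omega^p$ on $H_{[r]}\simeq\PP^d_\ZZ$. So $s_{p,p}$ is $(2\pi i)^p$ times the pullback of the $p$-th power of the hyperplane class. That class pulls back to $N$ times the hyperplane class of $X$, whose $p$-th power is $N$ times a generator of $H^{2p}(X,\ZZ)$. The left side of \eqref{eq:tate} is thus $(p+1)\log N$. On the other hand $a_K=N^{|K|-1}$, and
\[
 R(t)=\log N\sum_{k\geq2}\binom Nk(k-1)(t-1)^{k-2}=\log N\cdot\frac d{dt}\,\frac{t^N-1}{t-1}.
\]
Hence $R_p=(p+1)\log N$ as well.
\end{proof}

For the mirror, which we denote by $Z$, we apply the preceding sections with $G=J^\perp$ and $G^\vee=\langle J\rangle$. Then $a_K=1$ for all $K\neq[r]$. We need to know that the stratification computes the integral cohomology of $Z$ without any torsion above the middle degree. The double complex in the next proof is suggested by the Koszul complexes of Borisov \cite{Borisov}.

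\begin{lemma}\label{lem:resolution}
For $2p>d$, the complex
\[
 \mathcal C_p^k=\bigoplus_{\dim\sigma=d+p-k}H^k_c(Y_\sigma,\ZZ),\qquad k\geq2p,
\]
is a resolution of $H^{2p}(Z,\ZZ)$.
\end{lemma}

\begin{proof}
The complexes $\mathcal C_p$, for all $p$, form the first page of the spectral sequence of the stratification. It suffices to prove that
\begin{equation}\label{eq:vanishing}
 H^k(\mathcal C_p)=0\qquad\text{for }k>\max(d,2p).
\end{equation}
Indeed, the second page then consists, in degrees $>d$, of the groups $H^{2p}(\mathcal C_p)$. They emit no differential by parity, and they receive none because a stratum of dimension $<p$ has no cohomology in degree $2p-1$.

Put $j=p+1$. By Hattori's theorem and the K\"unneth formula, the Gysin map identifies the summand of $\mathcal C_p^k$ indexed by $\sigma$ with the kernel of
\begin{equation}\label{eq:kernel}
 \Lambda^jM_\sigma\longrightarrow\Lambda^j(M_\sigma/M_{K(\sigma)}).
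\end{equation}
The only exception is $\sigma=0$, $k=d$, which does not affect \eqref{eq:vanishing}. The differentials are the signed inclusions, as for the orbits of a toric variety.

By our choice of $Z$, the fan $\Sigma$ extends to a unimodular subdivision of the whole boundary of the orthant. The new cones have $M_K=0$, so the kernel of \eqref{eq:kernel} vanishes for them. Adding the cones $\sigma+\RR_{\geq0}J$ gives a unimodular subdivision $\overline\Sigma$ of $\RR^r_{\geq0}$. Write $\Nb_I=\Nb\cap\QQ^I$, and consider
\[
 \mathcal D=\bigoplus_{\sigma\in\overline\Sigma}\ \bigoplus_{l=0}^j\ZZ[\sigma\cap\Nb]_{j-l}\otimes\Lambda^l\Nb_{I(\sigma)}^\vee,
\]
where the subscript $j-l$ is the degree of the monomials, and the summand is placed in homological degree $\dim\sigma+l$. It has two commuting differentials. The Koszul differential is $\sum_nx^n\iota_n$, summed over the generators $n$ of $\sigma$. The cellular differential is the signed restriction to the facets of $\sigma$; it sends the monomials not lying on a facet to zero.

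The Koszul homology of the summand $\sigma$ is $\Lambda^j(\sigma^\perp\cap\Nb^\vee_{I(\sigma)})$, with $l=j$. For a boundary cone $\sigma$ this is the target of \eqref{eq:kernel}, and for $\sigma+\RR_{\geq0}J$ it is the source. As \eqref{eq:kernel} is surjective,
\[
 H^k(\mathcal C_p)=H_{d+2j-k}(\mathcal D)\qquad(k>d).
\]

We now take cellular homology first. It decomposes according to the monomial $x^n$. For each $I\supset\supp n$, the cones $\sigma\ni n$ with $I(\sigma)=I$ compute the local Borel--Moore homology of the open face $\RR^I_{>0}$ at $n$. This is $\ZZ$, in degree $|I|$. We are left with the complex of restriction maps
\[
 \bigoplus_{I\supset\supp n}\Lambda^l\Nb_I^\vee,\qquad\text{in degrees }|I|+l.
\]
If $n=0$, then $l=j$, and the non-zero terms have $|I|\geq j$ and degree $\geq2j$. If $n\neq0$, choose $i_0\in\supp n$. With $\varepsilon_i$ the standard basis of $\ZZ^r$, the vectors $\varepsilon_{i_0}$ and $(\varepsilon_i-\varepsilon_{i_0})/N$ for $i\in I\setminus\{i_0\}$ form compatible bases of the $\Nb_I$. Summed over $l$, the complex is then the tensor product of $\Lambda^\bullet\Nb_{\supp n}^\vee$ with one copy of the surjection $\Lambda^\bullet\ZZ\to\ZZ$ for each $i\notin\supp n$. Its homology lies at $I=[r]$, in degrees $\geq d+2$.

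So $H_h(\mathcal D)=0$ for $h<\min(2j,d+2)$. With $h=d+2j-k$, this is \eqref{eq:vanishing}.
\end{proof}

\begin{proposition}\label{prop:mirror}
The mirror $Z$ of the Fermat hypersurface has defect $1$.
\end{proposition}

\begin{proof}
Every non-zero $\alpha$ has full support, so the proof of Proposition \ref{prop:fermat} again reduces us to \eqref{eq:tate}. By Lemma \ref{lem:standard}(1), the standard lattices for $\alpha=0$ agree with $(2\pi i)^p\mathcal C_p$ on every stratum except the open one. There the index is \eqref{eq:open-index}, in degree $d+p$. By Lemma \ref{lem:resolution},
\[
 \log\|s_{p,p}\|-v_{2p}=(-1)^{d+p}\binom dp\log N.
\]
This equals $R_p$, because $R(t)=(t-1)^d\log N$.
\end{proof}

\section{Worldsheet torsion and the BCOV invariants of a mirror pair}
We now combine Theorem \ref{thm:geom} for $X$ and for $X^\vee$, and recognize the result as the formula of Theorem \ref{thm:cft}.

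\begin{theorem}\label{thm:comparison}
For every Greene--Plesser pair,
\[
 \TT=\frac{\htau(X)}{\rho(X)}\left(\frac{\htau(X^\vee)}{\rho(X^\vee)}\right)^{(-1)^{d+1}}.
\]
\end{theorem}

\begin{proof}
Passing to $X^\vee$ exchanges $\alpha$ with $\beta$ and $a_K$ with $b_K$. It multiplies $\chi$ by $(-1)^d$ and does not change $W_F(Q)$. We subtract $(-1)^d$ times the formula of Theorem \ref{thm:geom} for $X^\vee$ from the formula for $X$. The terms $\frac\chi{12}\log\Gamma_J$ cancel. The other $\Gamma$ values give
\[
 -\sum_{\Pc_\emptyset}\sg\bigl(\sw(\alpha)\log\Gamma_\alpha-\sw(\beta)\log\Gamma_\beta\bigr),
\]
which is their contribution to $\log\TT$ in Theorem \ref{thm:cft}.

Let $\mu^\vee$ be the function $\mu$ of $X^\vee$. By \eqref{eq:duality}, for $(\alpha,\beta)\in\Pc_F$,
\[
 \mu(\alpha,\beta)-(-1)^d\mu^\vee(\beta,\alpha)=\sum_{\supp\alpha\,\subset\,K\,\subset\,\supp\alpha\,\cup\,F}(-1)^{|K|}\Bigl(\sum_{i\in K}\log N_i-\log|G|\Bigr).
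\]
This vanishes if $|F|\geq2$, and equals $-\sg\log N_i$ if $F=\{i\}$. The remaining terms are therefore
\[
 \frac\chi{12}\log\frac{|G|}{|G^\vee|}+\sum_{\Pc_\emptyset}\sg W_\emptyset(Q)\Bigl(\sum_{\alpha_i\neq0}\log N_i-\log|G|\Bigr)-\sum_i\log N_i\sum_{\Pc_{\{i\}}}\sg W_{\{i\}}(Q).
\]
By \eqref{eq:W} and Proposition \ref{prop:weight2}, $\sum_{\Pc_\emptyset}\sg W_\emptyset(Q)=\chi/6$. So the orders of the groups contribute $-\frac\chi{12}\log(|G||G^\vee|)=-\frac\chi{12}\sum_i\log N_i$. The coefficient of $\log N_i$ is now the left side of \eqref{eq:local}. The right side of \eqref{eq:local} is the coefficient of $\log N_i$ in the first formula of Theorem \ref{thm:cft}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Theorem \ref{thm:comparison}, \eqref{eq:prediction} holds with $c=\rho(X)^{-1}\rho(X^\vee)^{(-1)^d}$. Part (1) follows from Propositions \ref{prop:fermat} and \ref{prop:mirror}, and part (3) from Proposition \ref{prop:rational}. For part (2), the two sums in Proposition \ref{prop:threefold} are exchanged on passing to the mirror. Hence $\rho(X)\rho(X^\vee)=|H_1(X,\ZZ)|^{-2}|H_1(X^\vee,\ZZ)|^{-2}$.
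\end{proof}

\begin{remark}
We spell out the powers of $5$ in \eqref{eq:quintic}. For the quintic, $\chi=-200$ and $|G^\vee|=5^4$. In Theorem \ref{thm:geom}, the first term contributes $200/3$ to the exponent, and the pairs with $|F|=0,1,5$ contribute $-152$, $140/3$ and $-1/3$. The total is $-39$. For the mirror, the corresponding contributions are $-50/3$, $-14/3$, $0$ and $1/3$, with total $-21$. In Theorem \ref{thm:cft}, the $204$ untwisted ground states contribute $-55$ and the $4$ twisted ones contribute $-5$. Thus neither manifold matches one sector of the field theory by itself, but the totals agree: $39+21=55+5$.
\end{remark}

\end{document}
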